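\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\sV}{\mathsf V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Entanglement Growth in Critical Disordered Chains]{Doubly Logarithmic Entanglement Growth\\ in Critical Disordered Quantum Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the XX chain with random bonds and the transverse-field Ising chain with random bonds and fields, started from the N\'eel state and from a polarized state, respectively. At the critical point, and for disorder of any strength, we prove that the mean entanglement entropy between the two halves of the chain equals $\frac{2\log 2-1}{3}\log\log t+O(1)$. Away from the critical point it stays bounded. This confirms predictions of Igl\'oi, Szatm\'ari and Lin and of Vosk and Altman. For the critical XX chain we also prove doubly logarithmic laws, with exact coefficients, for particle transport and particle number fluctuations.
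\end{abstract}

\maketitle

Keywords: XX Chain, Random Transverse-Field Ising Chain, Quantum Entanglement, Dyson Singularity

\vskip .3cm

MSC: 82B44

\allowdisplaybreaks

\section{Introduction}

\subsection{Motivation and Context}

This paper determines how fast entanglement grows in the two standard free-fermion chains with an infinite-randomness critical point. We prove that at criticality the mean entanglement entropy after a quench grows like $\log\log t$, with a coefficient that does not depend on the disorder distribution and with a bounded remainder. Off criticality there is no unbounded growth.

In homogeneous free-fermion chains, entanglement typically grows linearly in time \cite{CC}. Anderson localization stops this growth. Abdul-Rahman, Nachtergaele, Sims and Stolz \cite{ANSS}, building on \cite{HSS,PS,AS}, showed that it is bounded uniformly in time for XY chains whose one-particle eigenfunction correlator decays fast enough. Their idea is that the evolving state remains quasi-free, so that its entanglement is controlled by the part of the correlation matrix that connects the two subsystems. This part is in turn controlled by one-particle eigenfunctions. The localization hypothesis of \cite{ANSS} has to hold at all energies. It does not cover the XX chain with i.i.d.\ bonds and no field, nor the critical random Ising chain. In these models the localization length diverges at zero energy, where the density of states has Dyson's singularity \cite{Dy,ER}.

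Early simulations of the random-bond chain found logarithmic growth at short times \cite{DC}. In 2012, Igl\'oi, Szatm\'ari and Lin \cite{ISL} proposed, on the basis of numerics and of Fisher's strong-disorder renormalization group \cite{Fi1,Fi2}, that in the random Ising chain the entropy grows like $\log\log t$ at the critical point and saturates elsewhere. Vosk and Altman \cite{VA} derived the same law for the XX chain in the N\'eel state from a dynamical renormalization group, together with its coefficient. In their picture the spins form pairs that oscillate independently at widely different frequencies. Only pairs that straddle the cut contribute, and about $\frac13\log\log t$ of these have begun to oscillate by time $t$. The factor $\frac13$ is the one found by Le Doussal, Monthus and Fisher \cite{LMF} for Sinai's walk and by Refael and Moore \cite{RM} for ground states. The law has been tested numerically \cite{ZAS} and is widely accepted in physics; see \cite{TD} for a recent instance.

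To our knowledge, neither an upper nor a lower bound of this order has been proved, and it was not known rigorously that the entanglement is unbounded in time. The closest rigorous results concern Dyson's singularity in the integrated density of states \cite{KV}, the lowest eigenvalues and eigenvectors of Sinai's walk \cite{BF}, and the factor $\frac13$ for valleys of Brownian motion \cite{Ch}. For the static entanglement of disordered free fermions see \cite{MPS} and the survey \cite{PSh}.

We follow the route of \cite{ANSS}, but split each eigenvector into its parts on the even and on the odd sites. At small energy each part is concentrated near one point, as in Golosov's localization for Sinai's walk \cite{Go}, and the two points are far apart. We show that the eigenfunction correlator across the cut, formed with these parts, has a finite mean, even though the usual correlator does not. The method of \cite{ANSS} then bounds the \emph{error} in the picture of independent pairs. Both this correlator and the number of pairs are computed from a Riccati recursion at fixed energy. Here we use the random walk picture of Eggarter and Riedinger \cite{ER}, the integral equation of Dyson and Schmidt \cite{Dy,Sch}, and the transfer operator method of Kunz and Souillard \cite{KS,DKS}, which we make quantitative near zero energy by means of a Hardy inequality.

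\subsection{The Model and Main Results}

Let $J_x$, $x\in\Z$, be independent positive random variables whose law depends only on the parity of $x$. For even $n\ge2$ we consider the XX chain of $2n$ spins and the Ising chain of $n$ spins,
\begin{align}
H_{\rm XX}&=\frac12\sum_{x=-n+1}^{n-1}J_x\,(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}),\\
H_{\rm Is}&=-\frac12\sum_{j=-n/2+1}^{n/2-1}J_{2j}\,\sigma^1_j\sigma^1_{j+1}-\frac12\sum_{j=-n/2+1}^{n/2}J_{2j-1}\,\sigma^3_j ,
\end{align}
where $\sigma^1,\sigma^2,\sigma^3$ are the Pauli matrices. Throughout we assume that $\omega_x:=\log J_x^2$ has a density $\rho_x$ of bounded variation and that, for some $K\ge0$ and $\lambda\in(0,1]$,
\begin{equation}\label{eq:ass}
\omega_x\le K,\qquad \int e^{\lambda|z|}\,|d\rho_x|(z)<\infty .
\end{equation}
For example, $J_x$ may be uniform on $[0,1]$ or on any other bounded interval of positive numbers, however short. The chain is called \emph{critical} if
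\begin{equation}\label{eq:crit}
\E\log J_0=\E\log J_1 .
\end{equation}
In particular, it is critical if the $J_x$ are identically distributed.

For an initial state $\Psi$ let $\Psi_t=e^{-itH}\Psi$, and let $\langle\cdot\rangle_t$ be the expectation in $\Psi_t$. We cut the chain between the spins $0$ and $1$. The entanglement entropy $\cE(\Psi_t)$ is the von Neumann entropy of the reduced state of the left half, with natural logarithms. Constants $C,c>0$, including those in $O(\cdot)$, never depend on $n$, $t$ or the energy. We take the infinite volume limit first and write
\[
a_n(t)\simeq b(t)\qquad\text{if}\qquad \sup_{t\ge3}\ \limsup_{n\to\infty}|a_n(t)-b(t)|<\infty .
\]

By an up-down configuration we mean a joint eigenvector of all $\sigma^3_x$. The \emph{N\'eel state} has its up-spins on the even sites, and the \emph{domain wall state} has them on the sites $x\le0$. The first result concerns the number $\cN_+$ of up-spins in the right half of the XX chain.

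\begin{thm}\label{thm:transport}
Consider the critical XX chain. For the domain wall state,
\begin{equation}\label{eq:transport}
\E\,\langle\cN_+\rangle_t\simeq\frac16\log\log t .
\end{equation}
For the domain wall state and for the N\'eel state,
\begin{equation}\label{eq:variance}
\E\left(\langle\cN_+^2\rangle_t-\langle\cN_+\rangle_t^2\right)\simeq\frac1{24}\log\log t .
\end{equation}
\end{thm}

The main result is the corresponding law for the entanglement.

\begin{thm}\label{thm:main}
Consider the critical XX chain started from the N\'eel state or the domain wall state, or the critical Ising chain started from any up-down configuration. Then
\begin{equation}\label{eq:main}
\E\,\cE(\Psi_t)\simeq\frac{2\log2-1}{3}\,\log\log t .
\end{equation}
\end{thm}

The coefficient is the one predicted in \cite{VA} for the N\'eel state. The proof also justifies the picture of oscillating pairs for individual samples; see \eqref{eq:sampleXX} and \eqref{eq:sampleIs}.

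Now let $\mathcal Q$ be the set of all pure quasi-free states that are unentangled across the cut, with a definite number of up-spins in the case of the XX chain. It contains all up-down configurations. It also contains the products of quasi-free eigenstates of subchains studied in \cite{ANSS}, if the cut is one of the dividing points.

\begin{thm}\label{thm:upper}
For both models and all $t\ge3$,
\[
\limsup_{n\to\infty}\ \E\Big(\sup_{0\le s\le t}\ \sup_{\Psi\in\mathcal Q}\cE(\Psi_s)\Big)\le
\begin{cases}\frac23\log\log t+C&\text{if the chain is critical,}\\ C&\text{otherwise.}\end{cases}
\]
\end{thm}

Thus an area law for $\mathcal Q$ holds uniformly in time exactly when \eqref{eq:crit} fails. No spectral gap is assumed, so the second case includes the Griffiths phases. We do not treat singular disorder distributions, nor the saturation value reached when $t\to\infty$ at fixed $n$.

Section~\ref{sec:one} reduces both chains to one Jacobi matrix and states the estimates on its eigenvectors that we need. Theorem~\ref{thm:transport} is proved in Section~\ref{sec:transport}, and Theorems~\ref{thm:main} and~\ref{thm:upper} in Section~\ref{sec:ent}. The eigenvector estimates are proved in Section~\ref{sec:eig}.

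\section{On the Single-Particle Hamiltonian}\label{sec:one}

\subsection{Correlation matrices}

Let $M$ be the symmetric matrix on $\ell^2([-n+1,n])$ with $M_{x,x+1}=M_{x+1,x}=J_x$ and all other entries zero. Put $U_t=e^{-itM}$. Let $P$ be the projection onto the sites $x\le0$, and $Q=1-P$. We use the Jordan--Wigner transformation \cite{LSM}.

For the XX chain set $c_x=\frac12(\sigma^1_x-i\sigma^2_x)\prod_{y<x}(-\sigma^3_y)$. Then $H_{\rm XX}=\sum M_{xy}c_x^*c_y$, and we define $(\Gamma_t)_{xy}=\langle c_y^*c_x\rangle_t$.

For the Ising chain set $\gamma_{2j-1}=\sigma^1_j\prod_{k<j}\sigma^3_k$ and $\gamma_{2j}=\sigma^2_j\prod_{k<j}\sigma^3_k$. Then $H_{\rm Is}=\frac i2\sum J_x\gamma_x\gamma_{x+1}$. The operators $\eta_x=i^x\gamma_x$ satisfy $i[H_{\rm Is},\eta_x]=-i(M\eta)_x$, and we define $(\Gamma_t)_{xy}=\frac12\langle\eta_y^*\eta_x\rangle_t$.

In both cases $\Gamma_t=U_t\Gamma_0U_t^*$. For $\Psi\in\mathcal Q$ the state $\Psi_t$ is quasi-free and $\Gamma_0$ is a projection commuting with $P$. The entropy formula for quasi-free states (\cite{VLRK}, \cite[Lemma 4.1]{ANSS}) reads
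\[
\cE(\Psi_t)=\epsilon\,\tr h(P\Gamma_tP),\qquad h(p)=-p\log p-(1-p)\log(1-p),
\]
with $\epsilon=1$ for the XX chain and $\epsilon=\frac12$ for the Ising chain. Put
\[
\Sigma=2\Gamma_0-1,\qquad A_t=U_t^*PU_t-P .
\]
Then $[\Sigma,A_t]=2U_t^*[\Gamma_t,P]U_t$. Since $\Gamma_t$ is a projection, $P\Gamma_tQ\Gamma_tP=P\Gamma_tP-(P\Gamma_tP)^2$. So if $p_1,\dots,p_n$ are the eigenvalues of $P\Gamma_tP$ on the range of $P$, the singular values of $[\Sigma,A_t]$ are $2\sqrt{p_j(1-p_j)}$, each taken twice. Hence
\begin{equation}\label{eq:entropy}
\cE(\Psi_t)=\frac\epsilon2\tr\varphi\big(|[\Sigma,A_t]|\big),\qquad \varphi(s)=h\Big(\frac{1+\sqrt{1-s^2}}2\Big).
\end{equation}
We set $\varphi(s)=\log2$ for $s\ge1$. With $r=\sqrt{1-s^2}$ we have $\varphi'(s)=(s/r)\operatorname{artanh}r\in[0,1]$, so $\varphi$ is $1$-Lipschitz. Mirsky's inequality \cite{Mi} states that the ordered singular values of two matrices satisfy $\sum_j|s_j(B)-s_j(B')|\le\|B-B'\|_1$. Thus, for every $1$-Lipschitz function $f$,
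\begin{equation}\label{eq:mirsky}
\big|\tr f(|B|)-\tr f(|B'|)\big|\le\|B-B'\|_1 .
\end{equation}

\subsection{Eigenvectors}

The spectrum of $M$ is simple and symmetric, lies in $[-2e^{K/2},2e^{K/2}]$, and does not contain $0$. From now on, sums over $E$ run over the positive eigenvalues. Choose real eigenvectors $\psi_E$ with $\|\psi_E\|^2=2$, and let $\phi_E^0$ and $\phi_E^1$ be their restrictions to the even and the odd sites. These restrictions form an orthonormal basis, and $M\phi_E^0=E\phi_E^1$, $M\phi_E^1=E\phi_E^0$. Let $\Pi_E$ be the projection onto the span of $\phi^0_E$ and $\phi^1_E$. Define
\begin{gather*}
w_E=\big|\,\|P\phi_E^0\|^2-\|P\phi_E^1\|^2\big|,\qquad
\delta_E=\sum_{i=0,1}\|P\phi_E^i\|\,\|Q\phi_E^i\|,\\
\kappa_E(R)=\sum_{x\le0<y,\ y-x>R}W_xW_y\,|\psi_E(x)\psi_E(y)| .
\end{gather*}
Here $W_{2j-1}=W_{2j}=1+J_{2j-1}^{-2\theta}$ with $\theta=\lambda/4$. These weights only serve to handle very small fields in the Ising chain.

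If $\delta_E$ is small, each $\phi_E^i$ lies almost entirely on one side of the cut, and $w_E$ indicates whether the two sides differ. The quantity $\kappa_E$ corresponds to the usual eigenfunction correlator. Since $w_E$ is unchanged when $P$ is replaced by $Q$, we have
\begin{equation}\label{eq:compare}
w_E,\ \delta_E\ \le\ \|P\psi_E\|\,\|Q\psi_E\|\ \le\ \kappa_E(0).
\end{equation}

For each of these quantities $a_E$, let $I_n[a](E)$ be the density of the measure $B\mapsto\E\sum_{E\in B}a_E$ with respect to $dE/E$. Section~\ref{sec:eig} gives formulas for these densities and proves the following theorem.

\begin{thm}\label{thm:eig}
Let $E>0$ and $L=\max\{1,\log E^{-2}\}$.
\begin{itemize}
\item[(a)] For all $n$ and all $R\ge0$, $\ I_n[\kappa(R)](E)\le CL^4e^{-cR/L^2}$.
\item[(b)] In the critical case, $\ \lim_{n}I_n[w](E)=\dfrac2{3L}+O(L^{-9/8})$.
\item[(c)] In the critical case, $\ \limsup_{n}I_n[\delta](E)\le CL^{-3/2}$.
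\end{itemize}
\end{thm}

The bound in (c) is integrable against $dE/E$ near zero, while the main term in (b) is not.

\subsection{Pairs across the cut}

Let $P'$ be the projection onto the span of those basis vectors $\phi=\phi_E^i$ for which $\|P\phi\|^2>\frac12$. Let $\cS$ be the set of $E$ for which exactly one of $\phi_E^0,\phi_E^1$ has this property. Put
\[
A_t'=U_t^*P'U_t-P',\qquad \Delta_t=\sum_E\min\{1,Et\}\,\delta_E .
\]
The matrix $A'_t$ commutes with every $\Pi_E$ and vanishes on the blocks with $E\notin\cS$. For $E\in\cS$, order the two basis vectors so that $2P'-1=\sigma^3$ on the block. There $M=E\sigma^1$, and so
\begin{equation}\label{eq:block}
A_t'=\sin(Et)\,\big(\cos(Et)\,\sigma^2-\sin(Et)\,\sigma^3\big).
\end{equation}

\begin{lem}\label{lem:replace}
We have $|\one_{\cS}(E)-w_E|\le\delta_E$. If $B$ commutes with every $\Pi_E$ and $\|B\Pi_E\|\le2\min\{1,Et\}$, then $\|[B,P-P']\|_1\le C\Delta_t$. In particular, $\|A_t-A_t'\|_1\le C\Delta_t$.
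\end{lem}

\begin{proof}
For a basis vector $\phi$ let $m=\min\{\|P\phi\|,\|Q\phi\|\}$. Then
\[
\big|\,\|P'\phi\|^2-\|P\phi\|^2\big|=m^2\le\|P\phi\|\|Q\phi\|,\qquad \|(P-P')\phi\|=m\le\sqrt2\,\|P\phi\|\|Q\phi\| .
\]
The first inequality gives the first claim. The second gives $\|(P-P')\Pi_E\|_1\le\sqrt2\,\delta_E$, and summing over $E$ bounds the commutator. Finally, $A_t-A_t'=U_t^*[P-P',U_t-1]$.
\end{proof}

\begin{cor}\label{cor:average}
Let the chain be critical. Then $\E\Delta_t\simeq0$. Moreover, let $\Theta$ be continuous on $[0,\infty)$ with $|\Theta(s)|\le C\min\{1,s\}$, and let $\overline\Theta$ be a constant such that $\int_0^s(\Theta-\overline\Theta)$ is bounded in $s$. Then
\[
\E\sum_{E\in\cS}\Theta(Et)\simeq\frac{\overline\Theta}3\log\log t .
\]
\end{cor}

\begin{proof}
For fixed $t$, the function $\min\{1,Et\}L^4$ is integrable against $dE/E$ on bounded intervals. By \eqref{eq:compare} and Theorem~\ref{thm:eig}(a) we may therefore pass to the limit $n\to\infty$ under the energy integral. Part (c) gives $\limsup_n\E\Delta_t\le C$.

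By Lemma~\ref{lem:replace} we may then replace $\one_\cS(E)$ by $w_E$. The error term in part (b) and the energies outside $[1/t,1/e]$ contribute $O(1)$. What remains is
\[
\frac13\int_{1/t}^{1/e}\frac{\Theta(Et)\,dE}{E\log(1/E)} .
\]
The function $E\mapsto\Theta(Et)-\overline\Theta$ has an antiderivative of size $O(1/t)$, while $1/(E\log(1/E))$ is decreasing and at most $t$ on this interval. Integration by parts shows that replacing $\Theta$ by $\overline\Theta$ costs $O(1)$, and the claim follows.
\end{proof}

\section{Particle Transport and Number Fluctuations}\label{sec:transport}

We first evaluate functions of $[\Sigma,A_t]$ for the two initial states of the XX chain.

\begin{lem}\label{lem:XX}
For the N\'eel state and the domain wall state, and every $1$-Lipschitz $f$ with $f(0)=0$,
\[
\frac12\tr f\big(|[\Sigma,A_t]|\big)=\sum_{E\in\cS}f\big(|\sin 2Et|\big)+O(\Delta_t).
\]
\end{lem}

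\begin{proof}
By \eqref{eq:mirsky} and Lemma~\ref{lem:replace} we may replace $A_t$ by $A_t'$. For the N\'eel state, $\Sigma$ is multiplication by $(-1)^x$, so it acts as $\pm\sigma^3$ on each block. For the domain wall state $\Sigma=2P-1$, and Lemma~\ref{lem:replace} with $B=A_t'$ lets us replace it by $2P'-1$. By \eqref{eq:block}, both singular values of $[\sigma^3,A_t']$ on a block with $E\in\cS$ equal $|\sin2Et|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
For the domain wall state, $\langle\cN_+\rangle_t=\tr QU_tPU_t^*=\frac12\tr A_t^2$. Since $\|A_t\|,\|A_t'\|\le1$, Lemma~\ref{lem:replace} and \eqref{eq:block} give
\[
\langle\cN_+\rangle_t=\sum_{E\in\cS}\sin^2(Et)+O(\Delta_t).
\]
Corollary~\ref{cor:average} with $\overline\Theta=\frac12$ yields \eqref{eq:transport}. The total number of up-spins is fixed, so by Wick's rule the variance of $\cN_+$ is $\sum_jp_j(1-p_j)$. Lemma~\ref{lem:XX} with $f(s)=\frac14\min\{s^2,1\}$ shows that this equals $\frac14\sum_{E\in\cS}\sin^2(2Et)+O(\Delta_t)$. Now $\overline\Theta=\frac18$, which gives \eqref{eq:variance}.
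\end{proof}

\section{The Dynamical Entanglement Entropy}\label{sec:ent}

For the Ising chain in an up-down configuration, $\Sigma$ exchanges the sites $2j-1$ and $2j$, up to phases. It does not preserve the blocks. The next lemma shows that it maps the blocks in $\cS$ essentially into their orthogonal complement.

\begin{lem}\label{lem:Ising}
Let $\Sigma$ be as just described, and let $\Pi=\sum_{E\in\cS}\Pi_E$. Then $\|\Pi\Sigma\Pi\|_1\le C\,\Xi$, where $\Xi=\sum_EE^\theta\kappa_E(0)$. Moreover, $\E\,\Xi\le C$.
\end{lem}

\begin{proof}
Let $\Pi_{\le E}$ be the spectral projection of $M$ onto $[-E,E]$. Splitting $\Pi\Sigma\Pi$ into its two block triangular parts gives
\[
\|\Pi\Sigma\Pi\|_1\le2\sum_{E\in\cS}\sum_{i=0,1}\|\Pi_{\le E}\Sigma\phi_E^i\| .
\]
Fix $E\in\cS$ and $\phi=\phi_E^i$. Since $\Pi_{\le E}$ preserves the two sublattices, $\|\Pi_{\le E}\Sigma\phi\|$ is the supremum of $|\langle\phi',\Sigma\phi\rangle|$ over unit vectors $\phi'$ in the range of $\Pi_{\le E}$ that live on the sublattice opposite to $\phi$.

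Let $\{y,y'\}=\{2j-1,2j\}$, with $y$ on the sublattice of $\phi$, and let $P_j$ be the projection onto the sites $x\le2j-1$. Then
\[
J_{2j-1}|\phi(y)\phi'(y')|=|\langle\phi',[P_j,M]\phi\rangle|\le2E .
\]
Since $J_{2j-1}^{-\theta}\le W_y^{1-\theta}$, it follows that
\[
|\phi(y)\phi'(y')|\le(2E)^\theta\,\big(W_y|\phi(y)|\big)^{1-\theta}\,|\phi'(y')|^{1-\theta}.
\]
We sum over $j$ and apply H\"older's inequality with exponents $1/(1-\theta)$ and $1/\theta$. As $(1-\theta)/\theta\ge2$ and $\|W\psi_E\|_{\ell^1}\ge1$, we obtain $|\langle\phi',\Sigma\phi\rangle|\le(2E)^\theta\|W\psi_E\|_{\ell^1}$.

For $E\in\cS$, both $\|PW\psi_E\|_{\ell^1}$ and $\|QW\psi_E\|_{\ell^1}$ are at least $2^{-1/2}$. Their sum is therefore at most $2\sqrt2$ times their product $\kappa_E(0)$. This proves the first claim. The second follows from Theorem~\ref{thm:eig}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
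Note that $\varphi(|\sin2s|)=h(\cos^2s)$. For the XX chain, \eqref{eq:entropy} and Lemma~\ref{lem:XX} give
\begin{equation}\label{eq:sampleXX}
\cE(\Psi_t)=\sum_{E\in\cS}h\big(\cos^2(Et)\big)+O(\Delta_t).
\end{equation}

For the Ising chain we again replace $A_t$ by $A_t'$ in \eqref{eq:entropy}. Since $\Sigma$ is unitary and $\Sigma^2=1$, the matrix $[\Sigma,A_t']$ has the same singular values as $A_t'-B$, where $B=\Sigma A_t'\Sigma$. Put $B'=(1-\Pi)B(1-\Pi)$. From $A_t'=\Pi A_t'\Pi$ and Lemma~\ref{lem:Ising} we get
\[
\|B-B'\|_1\le2\|\Pi B\|_1\le2\|\Pi\Sigma\Pi\|_1\le C\,\Xi .
\]
The matrices $A_t'$ and $B'$ act on orthogonal subspaces, and $B$ is unitarily equivalent to $A_t'$. Two applications of \eqref{eq:mirsky} give $\tr\varphi(|A_t'-B|)=2\tr\varphi(|A_t'|)+O(\Xi)$. With \eqref{eq:block} and $\epsilon=\frac12$, this becomes
\begin{equation}\label{eq:sampleIs}
\cE(\Psi_t)=\sum_{E\in\cS}h\big(\cos^2(Et/2)\big)+O(\Delta_t+\Xi).
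\end{equation}
In both cases Corollary~\ref{cor:average} applies with
\[
\overline\Theta=\frac1\pi\int_0^\pi h(\cos^2s)\,ds=-\frac8\pi\int_0^{\pi/2}\cos^2s\,\log\cos s\,ds=2\log2-1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $\Psi\in\mathcal Q$ and $0\le s\le t$, formula \eqref{eq:entropy}, Lemma~\ref{lem:replace} and \eqref{eq:block} give
\begin{equation}\label{eq:sup}
\cE(\Psi_s)\le\|A_s\|_1\le2\sum_{E\in\cS}\min\{1,Et\}+C\Delta_t .
\end{equation}
In the critical case the claim follows from Corollary~\ref{cor:average}.

Now suppose that \eqref{eq:crit} fails. Let $M_\infty$ be the Jacobi matrix on $\ell^2(\Z)$, and let $e_x$ be a standard basis vector. Assume that $\E\log J_{x+1}<\E\log J_x$; in the other case the construction is reflected about $x$. Define $\chi$ on the sites $x+1,x+3,\dots$ by
\[
\chi_{x+1}=\frac1{J_x},\qquad\chi_{x+2j+1}=-\frac{J_{x+2j-1}}{J_{x+2j}}\,\chi_{x+2j-1},
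\]
and by zero elsewhere. For small $\alpha>0$ we have $\E(J_{x+1}/J_x)^\alpha<1$, and so $\E\|\chi\|^\alpha\le\sum_y\E|\chi_y|^\alpha\le C$. Since $M_\infty\chi=e_x$, the spectral measure of $e_x$ gives $[-r,r]$ mass at most $\min\{1,r\|\chi\|\}^2$. As $M\to M_\infty$ strongly, it follows that
\begin{equation}\label{eq:ids}
\limsup_{n\to\infty}\ \E\sum_{E\le r}\psi_E(x)^2\le Cr^\alpha .
\end{equation}

By \eqref{eq:compare} and Lemma~\ref{lem:replace}, the right side of \eqref{eq:sup} is at most
\[
C\sum_E\min\{1,Et\}\,\|P\psi_E\|\|Q\psi_E\| .
\]
The energies above $1/e$ contribute $O(1)$ to its mean by Theorem~\ref{thm:eig}(a). For $E\in(e^{-j-1},e^{-j}]$, $j\ge1$, we use
\[
\|P\psi_E\|\|Q\psi_E\|\le\sum_{|x|\le j^3}\psi_E(x)^2+\kappa_E(j^3).
\]
By \eqref{eq:ids} and Theorem~\ref{thm:eig}(a), this interval contributes at most $Cj^3e^{-\alpha j}+Cj^4e^{-cj}$ as $n\to\infty$. This is summable in $j$ and independent of $t$. The limit may be taken term by term because of the bound $Cte^{-j}j^4$, which holds for all $n$.
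\end{proof}

\section{On the Eigenvectors Near Zero Energy}\label{sec:eig}

It remains to prove Theorem~\ref{thm:eig}.

\subsection{The Riccati recursion}

Fix $E>0$, and solve $J_{x-1}\psi_{x-1}+J_x\psi_{x+1}=E\psi_x$ with $\psi_{-n}=0$ and $\psi_{-n+1}=1$. Almost surely no $\psi_x$ with $x>-n$ vanishes. By induction,
\begin{equation}\label{eq:D}
D_x:=\sum_{-n<y\le x}(-1)^{x-y}\psi_y^2=\frac{J_x\psi_x\psi_{x+1}}E .
\end{equation}
The variables $X_x=\psi_x^2/D_x$ and $Y_x=D_x/\psi_{x+1}^2$ satisfy $Y_{-n}=0$ and
\begin{equation}\label{eq:riccati}
Y_x=\frac{J_x^2}{E^2}\,X_x,\qquad X_{x+1}=\frac1{1-Y_x},\qquad\frac{D_x}{D_{x+1}}=X_{x+1}-1 .
\end{equation}
Note that $X_x$ depends only on the $J_y$ with $y<x$. We also need
\[
u_x=\frac1{|D_x|}\min\Big\{\sum_{y\le x\text{ even}}\psi_y^2,\ \sum_{y\le x\text{ odd}}\psi_y^2\Big\},\qquad v_x=\frac1{|D_x|^{1/2}}\sum_{y\le x}W_y|\psi_y| ,
\]
where the sums start at $-n+1$. In the step from $x$ to $x+1$, the minimum grows by $\min\{D_x,\psi_{x+1}^2\}$ if $D_x>0$ and is unchanged otherwise. Hence, with $\beta(y)=\one_{y>0}\min\{1,1/y\}$,
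\begin{equation}\label{eq:uv}
u_{x+1}=|X_{x+1}-1|\,\big(u_x+\beta(Y_x)\big),\qquad v_{x+1}=|X_{x+1}-1|^{1/2}v_x+W_{x+1}|X_{x+1}|^{1/2}.
\end{equation}

Let $(X',u',v')$ be the analogues of $(X_0,u_0,v_0)$ for the right half, obtained by the reflection $x\mapsto1-x$. The two triples are independent, have the same law, and do not involve $J_0$. The next lemma is spectral averaging over the bond at the cut.

\begin{lem}\label{lem:average}
Let $\varrho=\one_{X_0X'>0}\,\rho_0\big(\log\frac{E^2}{X_0X'}\big)$. Then
\[
I_n[w]=2\,\E\varrho,\qquad I_n[\kappa(0)]=2\,\E(\varrho\,v_0v'),\qquad I_n[\delta]=4\,\E\big(\varrho\sqrt{(1+u_0)u'}\big).
\]
\end{lem}

\begin{proof}
If an eigenvector $\psi_E$ vanishes at $0$, then $E$ is a common eigenvalue of the restrictions of $M$ to $[-n+1,-1]$ and $[1,n]$. These restrictions are independent, and a given $E>0$ is almost surely not an eigenvalue of either. The same applies at the site $1$. So for almost every choice of the other couplings, $\psi_E(0)\psi_E(1)\ne0$ for all positive eigenvalues and all $J_0>0$.

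Fix such a choice. By the Feynman--Hellmann formula, $\partial E/\partial J_0=\psi_E(0)\psi_E(1)$. Thus each eigenvalue is strictly monotone in $\omega_0$, and \eqref{eq:D} gives $|\partial\log E/\partial\omega_0|=w_E/2$. The solutions from the left and from the right match exactly when $J_0^2X_0X'=E^2$. So an energy with $X_0X'>0$ is an eigenvalue for exactly one value of $\omega_0$, and an energy with $X_0X'<0$ for none. Changing variables from $\omega_0$ to $\log E$ along each eigenvalue gives $I_n[a]=2\,\E(\varrho\,a_E/w_E)$.

For the solution $\psi_E$ we have $|D_0|=w_E$, and the same holds on the right half. Therefore
\[
\kappa_E(0)=w_Ev_0v',\qquad\delta_E=w_E\Big(\sqrt{(1+u_0)u'}+\sqrt{u_0(1+u')}\Big).
\]
The two terms in $\delta_E$ contribute equally by symmetry.
\end{proof}

Densities on $\R\setminus\{0\}$ will be taken with respect to $dy/|y|$. We put $\mathfrak h=L^2(\R\setminus\{0\},dy/|y|)$ and $f^\pm(z)=f(\pm e^z)$. Let $g_x^{(n)}$ be the density of $Y_x$. It is bounded by $\|\rho_x\|_\infty$.

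We use the following theorem of Furstenberg \cite[Part A, Chapters II and III]{BL}. Suppose that i.i.d.\ elements of $SL_2(\R)$ generate a noncompact closed group that leaves no nonempty finite subset of the projective line invariant. Then the induced Markov chain has a unique stationary law, this law has no atoms, and the chain converges to it weakly from every starting point.

The theorem applies to the M\"obius maps $Y_{2j}\mapsto Y_{2j+2}$. Varying $J_{2j+2}$ shows that the group contains a nontrivial dilation. So it is noncompact, and a finite invariant set would lie in $\{0,\infty\}$. But both of these points are almost surely mapped outside $\{0,\infty\}$.

Thus, as $n\to\infty$, the laws of $X_x$ and $Y_x$ converge to those of a solution of \eqref{eq:riccati} that is $2$-periodic in law. We call it the stationary chain. Its laws are absolutely continuous, and we write $g_x$ for the density of $Y_x$. Since translation is continuous in $L^2$, we have $g_x^{(n)}\to g_x$ in $\mathfrak h$. Since $\rho_0$ is bounded and has at most countably many discontinuities, we also have
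\begin{equation}\label{eq:Iw}
\lim_{n\to\infty}I_n[w](E)=2\,\E\,g_0(1/X_0),
\end{equation}
where the right side refers to the stationary chain.

\subsection{The stationary law}

In the critical case, $\log Y_x$ observed at every second step behaves, while $Y_x>1$, like a centered random walk. It is reflected near $L$ and absorbed near $0$ \cite{ER}. We need the resulting linear profile as a pointwise estimate.

\begin{lem}\label{lem:stationary}
Let the chain be critical and let $L=\log E^{-2}$ be sufficiently large. For the stationary chain,
\begin{equation}\label{eq:gupper}
g_x\le\frac CL,\qquad g_x^+(z)\le\frac{C(1+z_+)}{L^2},\qquad\int_{-\infty}^0g_x^+\le\frac C{L^2}.
\end{equation}
For $2L^{3/4}\le z\le L-2L^{3/4}$,
\begin{equation}\label{eq:gprofile}
g_x^+(z)=\frac z{L^2}+O(L^{-9/8}),\qquad g_x^-(z)=\frac{L-z}{L^2}+O(L^{-9/8}).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: an exact equation.} By \eqref{eq:riccati}, $Y_{x+1}<0$ if and only if $Y_x>1$. Hence $\nu=\PP(0<Y_x<1)$ is the same for both parities, and
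\begin{equation}\label{eq:norm}
\PP(Y_0>1)+\PP(Y_1>1)=1-\nu .
\end{equation}
Put
\[
F_x^+(z)=\PP(0<Y_x\le e^z),\quad F_x^-(z)=\PP(Y_x\le-e^z),\quad\pi_x^\pm(z)=\PP(\pm e^z<Y_x\le\pm e^z+1).
\]
Let $\zeta=L+\omega_{x+1}-z$, which is independent of $Y_x$. Then $Y_{x+1}\le-e^z$ means $1<Y_x\le1+e^\zeta$, and $0<Y_{x+1}\le e^z$ means $Y_x\le1-e^\zeta$. So
\begin{equation}\label{eq:DS}
F_{x+1}^-(z)=\E\,(F_x^++\pi_x^+)(\zeta)-\nu,\qquad F_{x+1}^+(z)=\E\,(F_x^-+\pi_x^-)(\zeta).
\end{equation}
Fix $x$, and let $\mu$ be the density of $\xi=\omega_{x+2}-\omega_{x+1}$. Combining the two equations and using periodicity, we find
\begin{equation}\label{eq:F}
F_x^+=\mu*F_x^+-\nu+r,\qquad r(z)=\mu*\pi_x^+(z)+\E\,\pi_{x+1}^-(L+\omega_x-z)\ge0 .
\end{equation}
By criticality $\E\xi=0$. Thus $k(z)=\E(z-\xi)_+-z_+$ is continuous, nonnegative and exponentially decaying. It satisfies $k(0)>0$ and $k''*F=\mu*F-F$. Its integral $b=\frac12\E\xi^2$ is the same for both parities. For $G=k*g_x^+$, equation \eqref{eq:F} becomes
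\begin{equation}\label{eq:G}
G'=\nu-r\le\nu .
\end{equation}

\emph{Step 2: upper bounds.} Since $k(0)>0$, we have $\int_z^{z+1}g_x^+\le C\sup_{[z,z+1]}G$. Also $\int_{-\infty}^0g_x^+=\nu$. With \eqref{eq:G} this gives, for $R>0$,
\[
G(-R)\le C\nu+C\sum_{j\ge0}e^{-c(R+j)}\big(G(-R)+\nu(R+j+1)\big).
\]
Fixing $R$ large, we obtain $G(-R)\le C\nu$. Hence $G(z)\le C\nu(1+z)$ for $z\ge0$.

Next, $Y_x>e^{L+K}$ forces $X_x>1$, that is, $0<Y_{x-1}<1$. So this event has probability at most $\nu$. Altogether, $\int_z^{z+1}g_x^+\le C\nu(1+\min\{z_+,L\})$ for all $z$. The variable $\omega_x$ is independent of $X_x$ and lies in a fixed bounded interval with probability at least $\frac12$. Therefore the law of $L+\log X_x$ on $\{X_x>0\}$ satisfies the same bound on unit intervals. Convolving with $\rho_x(z)\le Ce^{-\lambda|z|}$ gives
\begin{equation}\label{eq:gplus}
g_x^+(z)\le C\nu\big(1+\min\{z_+,L\}\big).
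\end{equation}
In particular, $\pi_x^+(z)\le C\nu e^{-z_+/2}$. We differentiate the first equation in \eqref{eq:DS}, letting the derivative fall on $\rho_{x+1}$ in the term with $\pi_x^+$. This gives
\begin{equation}\label{eq:gminus}
g_{x+1}^-(z)=\E\,g_x^+(L+\omega_{x+1}-z)+O(\nu)\le C\nu L .
\end{equation}
Moreover,
\[
\PP(-1<Y_{x+1}<0)=\PP(Y_x>1+e^{L+\omega_{x+1}})\le\nu+C\nu L\,\E(K-\omega_{x+1})\le C\nu L .
\]
These bounds hold for both parities, and they imply $\pi_x^-(z)\le C\nu Le^{-z_+}$. By \eqref{eq:ass}, the densities $\mu,\rho_x$ and their derivatives have exponential tails. Hence
\begin{equation}\label{eq:r}
r(z)+|r'(z)|\le C\nu\big(e^{-cz_+}+Le^{-c(L-z)_+}\big).
\end{equation}

\emph{Step 3: the profile.} By \eqref{eq:G} and \eqref{eq:r}, $G(z)=\nu z+O(\nu)$ for $0\le z\le L-\frac12L^{3/4}$. We have to remove the convolution with $k$. Let $m=\lceil L^{1/2}\rceil$ and $L^{3/4}\le z\le L-L^{3/4}$. For $j\le m$, the exponential Chebyshev inequality shows that $\mu^{*j}$ has mass at most $Ce^{-cL^{3/4}}$ outside $[-\frac12L^{3/4},\frac12L^{3/4}]$. Differentiating \eqref{eq:F} gives $g_x^+-\mu*g_x^+=r'$. Iterating this $m$ times and using \eqref{eq:r} and $G\le C\nu L$, we obtain
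\[
g_x^+(z)=\mu^{*m}*g_x^+(z)+O(\nu),\qquad\mu^{*m}*G(z)=\nu z+O(\nu).
\]
The Fourier transform of $\mu$ satisfies $|\hat\mu(q)|\le\min\{e^{-c\min\{q^2,1\}},Cq^{-2}\}$. By Plancherel's theorem, $\|(\mu^{*m})'\|_2\le Cm^{-3/4}$. Outside an interval of length $Cm$, the $L^1$ norm of $(\mu^{*m})'=\mu'*\mu^{*(m-1)}$ is at most $e^{-m}$. Therefore
\[
\|\mu^{*m}-b^{-1}k*\mu^{*m}\|_1\le C\|(\mu^{*m})'\|_1\le Cm^{-1/4}.
\]
Together with \eqref{eq:gplus}, this yields $g_x^+(z)=\nu z/b+O(\nu L^{7/8})$ in the stated range of $z$.

We integrate this and use Step 2 outside the range. It follows that $\PP(Y_x>1)=\frac{\nu L^2}{2b}(1+O(L^{-1/8}))$ for both parities. By \eqref{eq:norm}, $\nu=bL^{-2}(1+O(L^{-1/8}))$. This proves the claims for $g_x^+$, and those for $g_x^-$ follow from \eqref{eq:gminus}.
\end{proof}

\subsection{The transfer operator}

In this subsection criticality is not needed, and $L=\max\{1,\log E^{-2}\}$. Define positivity preserving operators on $\mathfrak h$ by
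\[
(\sV f)(y)=|y-1|^{-1/2}f(1-1/y),\qquad(\sC_xf)(y)=\E f(E^2y/J_x^2),\qquad\sT_x=\sC_x\sV .
\]
The operator $\sC_x$ is a contraction. If $y'=1/(1-y)$, then $dy'/|y'|=|y'-1|\,dy/|y|$. Hence $\sV$ is unitary. The same change of variables gives the following rule. Let $Z\ge0$ depend only on the $J_y$ with $y\le x$, and suppose that the measure $\E(Z;Y_x\in\cdot)$ has density $f$. Put $Z'=|X_{x+1}-1|^{1/2}Z$. Then
\begin{equation}\label{eq:rule}
\E(Z';X_{x+1}\in\cdot)\ \text{ has density }\sV f,\qquad\E(Z';Y_{x+1}\in\cdot)\ \text{ has density }\sT_{x+1}f .
\end{equation}

Introduce the quadratic form
\[
\cD(f)=\sum_\pm\iint_{|z-z'|\le2}|f^\pm(z)-f^\pm(z')|^2\,dz\,dz' .
\]
Its Fourier multiplier is comparable to $\min\{1,q^2\}$, and so is $1-|\hat\rho_x(q)|^2$. In the variable $z$, the operator $\sC_x$ is convolution with a translate of $\rho_x$. Therefore
\begin{equation}\label{eq:loss}
\cD(\sC_xf)\le\cD(f)\le C\big(\|f\|^2-\|\sC_xf\|^2\big).
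\end{equation}
The following Hardy inequality rests on the fact that $f$ and $\sV f$ cannot both be nearly constant unless they are small. Write $\ell(y)=1+\log_+|y|$.

\begin{lem}\label{lem:hardy}
For all $f\in\mathfrak h$, $\ \|f/\ell\|^2\le C\big(\cD(f)+\cD(\sV f)\big)$.
\end{lem}

\begin{proof}
Let $d=\cD(f)+\cD(\sV f)$. The map $y\mapsto1/(1-y)$ sends $[2,3]$ onto $[-1,-\frac12]$ and $[-2,-1]$ onto $[\frac13,\frac12]$. On each of the intervals $[2,3]$ and $[-2,-1]$, the function $f$ is within $C\sqrt d$ in norm of a constant. The same is true of $\sV f$ on the image interval. By unitarity, $f$ is then also within $C\sqrt d$ of a multiple of $|y/(1-y)|^{1/2}$. This function is not constant, so both coefficients are $O(\sqrt d)$.

Thus each of the four functions $f^\pm$, $(\sV f)^\pm$ has norm $O(\sqrt d)$ on a fixed interval. The discrete Hardy inequality, applied to their averages over unit intervals, now gives
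\[
\sum_\pm\int\frac{|f^\pm(z)|^2+|(\sV f)^\pm(z)|^2}{1+z^2}\,dz\le Cd .
\]
This proves the claim on $\{|y|\ge\frac12\}$. The norm of $f$ on $\{|y|\le\frac12\}$ equals the norm of $\sV f$ on $[\frac23,2]$, which is also $O(\sqrt d)$.
\end{proof}

\begin{lem}\label{lem:KS}
We have $\|\sT_{x+1}\sT_x\sT_{x-1}\|\le1-cL^{-2}$. If $(s_x)$ is a $2$-periodic sequence in $\mathfrak h$, then the unique $2$-periodic solution of
\begin{equation}\label{eq:rec}
f_x=\sT_xf_{x-1}+s_x
\end{equation}
satisfies $\|f_x\|\le CL\,S$, where $S=\max_x\|\ell s_x\|$.
\end{lem}

\begin{proof}
We may take all functions to be real. For any solution of \eqref{eq:rec} put $d_x=\|f_{x-1}\|^2-\|\sT_xf_{x-1}\|^2$. By \eqref{eq:loss}, $\cD(f_x)\le C(d_x+\|s_x\|^2)$ and $\cD(\sV f_x)\le Cd_{x+1}$. Lemma~\ref{lem:hardy} gives
\begin{equation}\label{eq:local}
\|f_x/\ell\|^2\le C\big(d_x+d_{x+1}+\|s_x\|^2\big).
\end{equation}
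On $\{|y|\le e^{L+K+1}\}$ we have $\ell\le CL$. On the complement, the norm of $\sT_xf_{x-1}$ is at most that of $\sV f_{x-1}$ on $\{|y|>e\}$, because $\omega_x\le K$. The latter equals the norm of $f_{x-1}$ on $\{|1-y|<1/e\}$, where $\ell\le2$. Using \eqref{eq:local} at $x$ and at $x-1$, we conclude that
\begin{equation}\label{eq:global}
\|f_x\|^2\le CL^2\big(d_{x-1}+d_x+d_{x+1}+\|s_{x-1}\|^2+\|s_x\|^2\big).
\end{equation}
If $s=0$, this implies $\|f_{x+1}\|^2\le CL^2(\|f_{x-2}\|^2-\|f_{x+1}\|^2)$, which is the first claim. Existence and uniqueness of the periodic solution follow.

For that solution, sum the identity $\|f_x\|^2=\|f_{x-1}\|^2-d_x+2\langle f_x,s_x\rangle-\|s_x\|^2$ over a period. By \eqref{eq:local},
\[
d_0+d_1\le2S\big(\|f_0/\ell\|+\|f_1/\ell\|\big)\le CS\,(d_0+d_1+S^2)^{1/2}.
\]
Hence $d_0+d_1\le CS^2$, and \eqref{eq:global} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eig}}

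By Lemma~\ref{lem:average}, the densities $I_n$ are given or bounded by values of the symmetric bilinear form
\[
\mathcal B(\alpha,\alpha')=\iint_{yy'>0}\rho_0\Big(\log\frac{E^2}{yy'}\Big)\,d\alpha(y)\,d\alpha'(y')=\int(\sC_0\alpha)(1/y')\,d\alpha'(y')
\]
on positive measures. Here $\sC_0\alpha$ is the density obtained from $\alpha$ by multiplying the variable by $J_0^2/E^2$. If $\alpha'$ has a density $f'\in\mathfrak h$, then $\mathcal B(\alpha,\alpha')\le\|\sC_0\alpha\|\,\|f'\|$. If $\alpha$ has total mass $|\alpha|$, then $\sC_0\alpha$ is bounded by $C|\alpha|$, both pointwise and in $\mathfrak h$.

(a) By \eqref{eq:uv} and \eqref{eq:rule}, the densities $f_x$ of $\E(v_x;Y_x\in\cdot)$ solve \eqref{eq:rec} with $f_{-n}=0$, where $s_x$ is the density of $\E(W_x|X_x|^{1/2};Y_x\in\cdot)$. For $a\ge2$ we have $\PP(|X_x|>a)=\PP(|1-Y_{x-1}|<1/a)\le C/a$. Also $\E W_x^3\le C$. By H\"older's inequality, $\E(W_x|X_x|^{1/2})\le C$.

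It follows that $s_x$ is the convolution of a measure of bounded mass with $\rho_x$ if $x$ is even, and with $(1+e^{-\theta z})\rho_x(z)$ if $x$ is odd. So $\|s_x\|\le C$, and the first claim of Lemma~\ref{lem:KS} gives $\|f_x\|\le CL^2$. The measure $\E(v_0;X_0\in\cdot)$ is the sum of a measure with density $\sV f_{-1}$ and a measure of bounded mass. The bounds on $\mathcal B$ now give $I_n[\kappa(0)]\le CL^4$.

For $R\ge4$, every term of $\kappa_E(R)$ has one of its two sites at distance at least $R/2$ from the cut. By symmetry we may take it to be the left one. Restricting the sum in $v_0$ to such sites removes all sources within that distance of the cut. Then $\|f_{-1}\|\le CL^2e^{-cR/L^2}$, and (a) follows.

For bounded $L$, the estimates in (b) and (c) follow from (a) and \eqref{eq:compare}. So let $L$ be large.

(b) We evaluate \eqref{eq:Iw}. The variable $1/X_0$ has the sign of $Y_0$, and $\log|1/X_0|=L+\omega_0-\log|Y_0|$. By \eqref{eq:gprofile}, outside an event of probability $O(L^{-1/8})$ we have $|\omega_0|\le L^{3/4}$ and $3L^{3/4}\le\log|Y_0|\le L-3L^{3/4}$. The exceptional event contributes $O(L^{-9/8})$ because $g_0\le C/L$. Applying \eqref{eq:gprofile} both to $g_0(1/X_0)$ and to the law of $Y_0$, and adding the two signs, we get
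\[
\lim_{n\to\infty}I_n[w]=4\int_0^L\frac{z(L-z)}{L^4}\,dz+O(L^{-9/8})=\frac2{3L}+O(L^{-9/8}).
\]

(c) Put $Z_x=\sqrt{u_x}+\sqrt{\beta(Y_x)}$. We have $u_{-n+1}=0$, and $\sqrt{u_{x+1}}\le|X_{x+1}-1|^{1/2}Z_x$ by \eqref{eq:uv}. By \eqref{eq:rule} and induction, the density of $\E(Z_x;Y_x\in\cdot)$ is at most $f_x^{(n)}$, the solution of \eqref{eq:rec} with $f^{(n)}_{-n}=0$ and sources $\sqrt\beta\,g_x^{(n)}$. Hence the density of $\E(\sqrt{u_0};X_0\in\cdot)$ is at most $\sV f_{-1}^{(n)}$. Since $\sqrt{1+u_0}\le1+\sqrt{u_0}$, Lemma~\ref{lem:average} gives
\[
I_n[\delta]\le4\,\big(\|g_0^{(n)}\|+\|f_{-1}^{(n)}\|\big)\,\|f_{-1}^{(n)}\| .
\]
The sources are uniformly bounded in $\mathfrak h$ and converge to $s_x=\sqrt\beta\,g_x$. By the first claim of Lemma~\ref{lem:KS}, $f_{-1}^{(n)}$ converges to the value $f_{-1}$ of the periodic solution with these sources. By \eqref{eq:gupper},
\[
\|\ell s_x\|^2=\int_{-\infty}^0g_x^+(z)^2\,dz+\int_0^\infty(1+z)^2e^{-z}g_x^+(z)^2\,dz\le CL^{-4}.
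\]
The second claim of Lemma~\ref{lem:KS} then gives $\|f_{-1}\|\le C/L$. Finally, $\|g_0\|^2\le\sup g_0\le C/L$. Thus $\limsup_nI_n[\delta]\le CL^{-3/2}$. \qed

\end{document}
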